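\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{hyp}{Assumption}
\newcommand{\tf}{\mathtt{F}}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gl}{\lambda}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\md}{\mathrm{mid}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

\title[Pinning with non-summable correlations]{On the Weinrib--Halperin criterion for the pinning model in a non-summable Gaussian environment}
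\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pinning model with return exponent $\ga$ in a Gaussian environment whose correlations are convex and decay like $n^{-a}$, with $a<1$. The annealed free energy is then infinite and the quenched one never vanishes. For this reason the Weinrib--Halperin prediction, that weak disorder is irrelevant when $\ga<a/2$, has been neither confirmed nor refuted. We prove that for $\ga<a/2$ the homogeneous transition survives at weak coupling $\gb$. Above a pseudo-critical point, the quenched free energy is asymptotic to the homogeneous one, up to a rounding term $\exp(-(\cR+o(1))\gb^{-2/(1-a)})$ for which we have matching bounds. The constant $\cR$ comes from an inequality of Hardy--Littlewood--Sobolev type, which holds exactly when $\ga\le a/2$. For every $\ga>0$ we also find the sharp logarithmic asymptotics of the free energy in the repulsive region. They show that no such transition survives when $\ga>a/2$.
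\end{abstract}

\maketitle

\section{Introduction}

Throughout, $x_+=\max(x,0)$, intervals are intervals of integers, and $c,C$ are positive constants that may change from line to line.

\subsection{The pinning model}
General background can be found in \cite{G}.

\smallskip\noindent{\it Renewal sequence.}
Let $\tau$ be a recurrent renewal process with law $\bP$ and $\tau_0=0$. We assume that, for some $\ga>0$,
\[
K(n):=\bP(\tau_1=n)>0\quad\text{for all }n\ge1,\qquad K(n)\sim c_K\,n^{-1-\ga},
\]
and we write $\bar K(\ell)=\sum_{n>\ell}K(n)$.

\smallskip\noindent{\it Disorder sequence.}
Let $\go=(\go_n)_{n\in\mathbb Z}$ be a centered stationary Gaussian sequence with law $\bbP$, and let $\rho_n=\bbE[\go_0\go_n]$.

\begin{hyp}\label{hyp}\rm
The sequence $(\rho_n)_{n\ge0}$ is convex, $\rho_0=1$, and $\rho_n\sim c_\rho n^{-a}$ with $c_\rho>0$ and $a\in(0,1)$.
\end{hyp}

Examples are $\rho_n=(1+|n|)^{-a}$ and fractional Gaussian noise with Hurst index $H=1-a/2$.

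\smallskip\noindent{\bf The free energy.}
For $\gb\ge0$ and $h\in\mathbb R$, the quenched free energy is the almost sure limit
\[
\tf(\gb,h)=\lim_{N\to\infty}\frac1N\log\bE\Big[e^{\sum_{n=1}^N(\gb\go_n+h)\ind_{\{n\in\tau\}}}\ind_{\{N\in\tau\}}\Big].
\]
The homogeneous free energy $\tf_0(u)=\tf(0,u)$ vanishes for $u\le0$. For $u>0$ it solves $\sum_nK(n)e^{-n\tf_0(u)}=e^{-u}$. As $u\downarrow0$ one has $\tf_0(u)=u^{\max(1,1/\ga)+o(1)}$, and $\tf_0(u)\sim cu^{1/\ga}$ if $\ga<1$.

\subsection{The main results}
For IID charges, weak disorder does not change the critical behavior when $\ga<1/2$ \cite{A,T,La}, in agreement with the Harris criterion. This extends to finite-range correlations \cite{P}. For summable correlations, Berger \cite{B13} proved a smoothing inequality, and Berger and Poisat \cite{BP} computed the weak coupling limit of the critical curve when $\bE[\tau_1]<\infty$. The localized phase is studied in \cite{GLZ}. In all these results, correlations affect constants but not the threshold $\ga=1/2$.

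Weinrib and Halperin \cite{WH} predicted that the threshold does move when $a<1$. Disorder should then be irrelevant for $\ga<a/2$ and relevant for $\ga>a/2$. There is an obstacle even to stating this. The annealed free energy is infinite, and Berger \cite{B13} proved that $\tf(\gb,h)>0$ for all $\gb>0$ and all $h$, with
\begin{equation}\label{berger}
\tf(\gb,h)\ge\exp\big(-C|h|(|h|/\gb^2)^{1/(1-a)}\big)\qquad\text{for }h\le-1 .
\end{equation}
So there is no critical point and no critical exponent; see also \cite{B14,BT}. Part of the region $\ga>a/2$ has since been treated through scaling limits of a Wick-ordered partition function \cite{LSWZ,SWW}. The region $\ga<a/2$ is listed as open in \cite[Section 1.4]{SWW}, where a new criterion for irrelevance is asked for.

We show that the classical criterion can be kept, provided that one allows an exponentially small error, and we compute this error. Let
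\[
\psi(m)=\sup_{u\in\mathbb R}\{mu-\tf_0(u)\},\qquad m\in[0,1],
\]
be the entropic cost of a contact density $m$. It is convex and continuous, with $\psi(0)=0$ and $\psi(1)=-\log K(1)$. A \emph{profile} is a non-zero, compactly supported step function $\mu:\mathbb R\to[0,1]$. For $h\le0$ we set
\[
\cE_h(\mu)=\int\big(\psi(\mu)+|h|\mu\big),\qquad
D(\mu)=c_\rho\iint\frac{\mu(s)\mu(t)}{|s-t|^a}\,ds\,dt,\qquad
\kappa(h)=\inf_\mu\frac{(1+\cE_h(\mu))^2}{2D(\mu)} .
\]

\begin{proposition}\label{prop:kappa}
The function $\kappa$ is finite and continuous on $(-\infty,0]$, and positive on $(-\infty,0)$. Moreover,
\[
\kappa(0)>0\iff\ga\le a/2,\qquad\text{and}\qquad
\kappa(h)\sim\frac{(1-a)\,|h|^{2-a}}{c_\rho\,a^a(2-a)^{1-a}}\quad\text{as }h\to-\infty .
\]
\end{proposition}

Our main result is the following.

\begin{theorem}\label{thm:irr}
Suppose that $\ga<a/2$, and set
\[
L=\gb^{-2/(1-a)},\qquad \cR=\big((1-\ga)^a\kappa(0)\big)^{1/(1-a)} .
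\]
There is a function $h_*(\gb)$, tending to $0$ as $\gb\downarrow0$, with the following property. For every $\gep>0$, all $\gb$ small enough and all $u\ge0$,
\begin{equation}\label{main}
(1-\gep)\tf_0(u)+e^{-(\cR+\gep)L}\ \le\ \tf(\gb,h_*(\gb)+u)\ \le\ (1+\gep)\tf_0(u)+e^{-(\cR-\gep)L}.
\end{equation}
\end{theorem}

The second result holds for every return exponent.

\begin{theorem}\label{thm:rep}
Let $\ga>0$. Then
\[
\log\tf(\gb,h)\sim-\Big(\frac{(1+\ga)^a\,\kappa(h)}{\gb^2}\Big)^{1/(1-a)},
\]
both as $\gb\downarrow0$ with $h<0$ fixed, and as $h\to-\infty$ with $\gb>0$ fixed.
\end{theorem}

Together they give the Weinrib--Halperin dichotomy.

\begin{corollary}\label{cor}
Say that the transition \emph{survives} if there are $h_*(\gb)$ and $c>0$ such that, as $\gb\downarrow0$, one has $\tf(\gb,h_*(\gb))\le\exp(-c\gb^{-2/(1-a)})$ and $\tf(\gb,h_*(\gb)+u)\to\tf_0(u)$ for every $u>0$. The transition survives if $\ga<a/2$, and does not if $\ga>a/2$.
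\end{corollary}

\begin{proof}
The first claim is contained in Theorem \ref{thm:irr}. For the second, note that $|\tf(\gb,h)-\tf_0(h)|\le\gb$, so survival forces $h_*(\gb)\to0$. Hence $\tf(\gb,h_*(\gb))\ge\tf(\gb,h)$ for any fixed $h<0$ and small $\gb$. Since $\kappa(h)\to0$ as $h\uparrow0$, this contradicts Theorem \ref{thm:rep}.
\end{proof}

Some comments are in order.

\smallskip\noindent{\bf 1.} By \eqref{main}, the homogeneous exponent $1/\ga$ and the homogeneous amplitude both hold for all $u\ge e^{-(\ga\cR-\gep)L}$. Below $h_*(\gb)$, the free energy is at most $e^{-(\cR-\gep)L}$ by monotonicity. The irrelevance threshold is thus $a/2$, although no annealed model is available for comparison.

\smallskip\noindent{\bf 2.} Both theorems are governed by \emph{droplets}: stretches of length of order $L$ on which the environment is atypically attractive. A droplet of weight $e^x$ has probability about $e^{-y}$, where $y=\kappa(h)x^a/\gb^2$. For $h<0$, moving from one droplet to the next costs $e^{-(1+\ga)y}$. At the pseudo-critical point it costs only $e^{-(1-\ga)y}$, because the polymer uses the critical Green function $n^{\ga-1}$. Equating gain and cost gives the two constants.

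\smallskip\noindent{\bf 3.} Theorem \ref{thm:rep} gives the upper bound matching \eqref{berger}, with the exact constant. It says that the rare-stretch strategy of Monthus \cite{M} and Bodineau--Giacomin \cite{BG} is optimal on the logarithmic scale.

\smallskip\noindent{\bf 4.} We do not decide whether the transition survives in the marginal case $\ga=a/2$, and we do not treat the copolymer model.

\subsection{Outline of the proofs}
Section \ref{sec:pre} splits the environment into independent scales. In Section \ref{sec:drop} we estimate the probability of droplets and prove Theorem \ref{thm:rep}. The upper bound applies the fractional moment method of \cite{DGLT} after the best droplets have been removed.

Section \ref{sec:rg} develops a renormalization scheme in $L^p$, $p>1/(1-\ga)$, for environments whose component at scale $\ell$ is much smaller than $\ell^{-\ga}$. It uses the regeneration that occurs at excursions longer than the range of dependence, an idea taken from \cite{P}. The exponent $1/(1-\ga)$ is the one found by Lacoin and Sohier \cite{LS} for heavy-tailed IID disorder. A second moment computation would not reach the constant $\cR$.

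In Section \ref{sec:crit} the scheme is used twice. The first run treats a truncated environment and provides a priori bounds. With these we put back all large values of the field except the best droplets, and run the scheme again. Separating small and large fields is a classical device, see for instance \cite{BK}. The droplet picture is the optimal fluctuation heuristic for smeared transitions, see \cite{V}. Proposition \ref{prop:kappa} is proved in the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Partition functions}
For a potential $V=(V_n)_{n\in\mathbb Z}$, integers $m\le n$ and an interval $I$, let
\[
Z_V(m,n)=\sum_{m=t_1<\dots<t_j=n}\ \prod_{i<j}K(t_{i+1}-t_i)\prod_{i\le j}e^{V_{t_i}},\qquad
Z_V(I)=\sum_{m\le n\in I}Z_V(m,n),
\]
and $Z^*_V(I)=1+Z_V(I)$. These are increasing and convex in $V$. Since $K\le1$, any partition of $I$ into intervals $I_j$ gives
\begin{equation}\label{sub}
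Z_V^*(I)\le\prod_jZ^*_V(I_j).
\end{equation}
Our random potentials will be integrable and ergodic under every shift. The limit $\tf(V)=\lim\frac1N\log Z_V^*([1,N])$ then exists, $\tf(\gb,h)=\tf(h+\gb\go)$, and
\begin{equation}\label{lip}
\tf(V)\le\tf(V')+\bbE(V_0-V_0')_+ .
\end{equation}
For a constant potential $u$, the kernel $e^uK(n)e^{-n\tf_0(u)}$ has mass at most one, and $u\le\tf_0(u)+\psi(1)$. Therefore
\begin{equation}\label{pure}
\log Z_u^*(I)\le|I|\,\tf_0(u)+C\log(2|I|).
\end{equation}

We use the rare-stretch bound of \cite{BG} in the following form.

\begin{lemma}\label{lem:rare}
If $\bbP(Z_V([1,N])\ge e^x)\ge\pi>0$, then $\tf(V)\ge\frac\pi N\big(x-(1+\ga)\log(N/\pi)-C\big)$.
\end{lemma}

\begin{proof}
Cut $\mathbb N$ into blocks of length $N$. Let the polymer visit exactly those blocks whose partition function is at least $e^x$; they have density $\pi'\ge\pi$. A jump between two such blocks whose indices differ by $d$ has weight at least $c(dN)^{-1-\ga}$. The ergodic theorem and the concavity of the logarithm give the bound with $\pi'$ in place of $\pi$. Where it is positive, the bound increases with $\pi'$.
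\end{proof}

\subsection{Decomposition into scales}
As in P\'olya's criterion, convexity gives $\rho_n=\sum_{r\ge1}\nu_r(r-|n|)_+$, where $\nu_r=\rho_{r-1}-2\rho_r+\rho_{r+1}\ge0$. So we can take independent standard Gaussians $g_{r,x}$ and write $\go=\sum_{k\ge0}\go^k$, with
\[
\go^k_n=\sum_{2^{k-1}<r\le2^k}\sqrt{\nu_r}\sum_{n-r<x\le n}g_{r,x}.
\]
The sequences $\go^k$ are independent and have non-negative correlations, and $\go^k$ has range of dependence $2^k$. For $k\ge2$ we have $\sum_{r>2^{k-1}}r\nu_r\le2\rho_{2^{k-2}}$. Hence, for all $k$,
\begin{equation}\label{var}
\bbE(\go^k_n)^2\le C2^{-ak},\qquad\bbE(\go_n^k-\go_m^k)^2\le C|n-m|2^{-(1+a)k}.
\end{equation}
Given a length $L$ and constants $0<\delta<1<R$, we call the scale $k$ \emph{short} if $2^k\le\delta L$, \emph{long} if $2^k>RL$, and \emph{intermediate} otherwise. The sum of the intermediate scales is denoted by $\go^\md$.

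\section{On the repulsive region: droplets}\label{sec:drop}

We treat two regimes together.
\begin{itemize}
\item[(A)] $\gb\downarrow0$, $h\le0$ is fixed with $\kappa(h)>0$, and $\sigma:=1$.
\item[(B)] $\gb$ is fixed, $h\to-\infty$, and $\sigma:=|h|$.
\end{itemize}
We set $L=(\sigma/\gb^2)^{1/(1-a)}$, $\cL=\sigma L$ and $\bar\kappa=\lim\kappa(h)\sigma^{a-2}$. Note that $\gb^2L^{2-a}=\cL$. Dilating a profile by $s$ multiplies $\cE_h$ by $s$ and $D$ by $s^{2-a}$, so
\begin{equation}\label{scal}
\inf_\mu\frac{(x+\cE_h(\mu))^2}{2D(\mu)}=\kappa(h)x^a\qquad\text{for all }x>0 .
\end{equation}

\subsection{Lower bound in Theorem \ref{thm:rep}}

\begin{lemma}\label{lem:low}
Let $x>0$ and $y>\bar\kappa x^a$. For $L$ large there are an integer $n=O(L)$, weights $m_i\in[0,1]$ with $\mathrm{Var}(\sum_im_i\go_i)\ge cL^{2-a}$, and an event $\cD=\{\sum_{i=0}^nm_i\go_i\ge z\}$ such that $\bbP(\cD)=e^{-y\cL}$ and $Z_{h+\gb\go}(0,n)\ge e^{x\cL}$ on $\cD$.
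\end{lemma}

\begin{proof}
Let $\bar\cE(\mu)$ be $\cE_h(\mu)$ in regime (A) and $\int\mu$ in regime (B). Choose $\mu$ with $(x+\bar\cE(\mu))^2<2yD(\mu)$. This is possible by \eqref{scal} in regime (A), and by the Appendix in regime (B). By continuity we may assume that $\mu$ takes values in $(0,1)$ on some $[0,A]$ and vanishes elsewhere.

The function $(k,N)\mapsto\log\bP(\tau_k=N)$ is superadditive. So for $m\in(0,1)$, $\frac1N\log\bP(\tau_{\lfloor mN\rfloor}=N)$ has a limit, which is concave in $m$. Its Legendre transform is $\tf_0$, so the limit is $-\psi(m)$. For each value $m$ of $\mu$, fix $k,N$ with $|k/N-m|\le\gep$ and $\bP(\tau_k=N)\ge e^{-N(\psi(m)+\gep)}$.

Dilate $\mu$ by $L$ and, up to rounding, tile each of its steps with intervals of the corresponding length $N$. Condition $\tau$ to cross each tile in exactly $k$ jumps, and let $m_i$ be the conditional probability that $i\in\tau$. Jensen's inequality gives
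\[
\log Z_{h+\gb\go}(0,n)\ge\gb\sum_im_i\go_i-\big(\bar\cE(\mu)+O(\gep)\big)\cL .
\]
The weights are periodic on each step, so $\gb\sum_im_i\go_i$ has variance $(D(\mu)+O(\gep))\cL$. For small $\gep$, the right-hand side is therefore at least $x\cL$ with probability larger than $e^{-y\cL}$. Raise the threshold to get equality.
\end{proof}

If $x>(1+\ga)y$, Lemmas \ref{lem:rare} and \ref{lem:low} give $\tf(\gb,h)\ge e^{-(y+o(1))\cL}$. We can take $x$ close to $((1+\ga)\bar\kappa)^{1/(1-a)}$ and $y$ close to $((1+\ga)^a\bar\kappa)^{1/(1-a)}$. This is the lower bound in Theorem \ref{thm:rep}.

\subsection{Removing the best droplets}
Fix $\delta$, $R$ and $t\ge1$, and let $W=h+t\gb\go^\md$.

\begin{lemma}\label{lem:tail}
Fix $A,x>0$. Uniformly over intervals with $|I|\le AL$,
\[
\bbP\big(\log Z^*_{W_+}(I)\ge x\cL\big)\le\exp\big(-(\bar\kappa t^{-2}x^a-o(1))\cL\big).
\]
\end{lemma}

\begin{proof}
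Fix $x'<x$, and then a small $\gep$. Cover $I$ by a bounded number $n_0$ of consecutive blocks of length $b=\lfloor\eta L\rfloor$. Let $\bar\go_j$ be the average of $\go^\md$ on block $j$. By \eqref{var}, if $i$ is in block $j$ then $t\gb(\go_i^\md-\bar\go_j)$ has variance at most $C\eta\sigma^2/\cL$. So for small $\eta$ all these variables are at most $\gep\sigma$, except on an event of negligible probability. Outside that event, \eqref{sub} and \eqref{pure} give
\[
\log Z^*_{W_+}(I)\le G+C\gep\cL,\qquad
G:=b\sum_j\tf_0(h+t\gb\bar\go_j)=\sup_\mu\Big\{t\gb b\sum_j\mu_j\bar\go_j-\cE_h(\mu)\Big\},
\]
where $\mu$ takes the value $\mu_j\in[0,1]$ on block $j$.

If $G>x'\cL$, then one of the linear forms $t\gb b\sum_j\mu_j\bar\go_j/(x'\cL+\cE_h(\mu))$ exceeds $1$. The correlations of $\go^\md$ are at most $\rho$, so $b\sum_j\mu_j\bar\go_j$ has variance at most $(1+o(1))D(\mu)$, uniformly in $\mu$. By \eqref{scal}, each of these linear forms has variance at most $(1+o(1))t^2/(2\bar\kappa x'^a\cL)$.

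Write $(\bar\go_j)$ as a linear image of a standard Gaussian vector of $\mathbb R^{n_0}$. On the event $G>x'\cL$, the squared norm of this vector is at least $(2-o(1))\bar\kappa t^{-2}x'^a\cL$. Since $n_0$ is bounded, the claim follows by letting $x'\uparrow x$.
\end{proof}

Cut $\mathbb Z$ into \emph{cells} of length $T=\lceil RL\rceil$, and fix $\eta>0$. A cell is \emph{active} if $\gb\go_n^\md>\eta\sigma$ at one of its sites. A \emph{string} is a union of consecutive cells, and it is active if all its cells are.

\begin{lemma}\label{lem:cap}
Let $p,x_0>0$ satisfy $px_0<\bar\kappa t^{-2}x_0^a$. There is a stationary potential $\hat W\le W$, such that $\hat W_n$ depends only on $\go^\md$ within distance $O(L)$ of $n$, with
\[
\bbP(\hat W_0\ne W_0)+\bbE(W_0-\hat W_0)\le\exp\big(-(\bar\kappa t^{-2}x_0^a-o(1))\cL\big).
\]
Moreover, if $S_1,S_2,\dots$ are disjoint, pairwise non-adjacent strings with $j_1,j_2,\dots$ cells, then
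\begin{equation}\label{strings}
\bbE\Big[\prod_iZ^*_{\hat W_+}(S_i)^p\,\ind_{\{S_i\text{ active}\}}\Big]\le\prod_ie^{-cj_i\cL}.
\end{equation}
\end{lemma}

\begin{proof}
Alternate cells are independent. So by \eqref{var}, a string of $j$ cells is active with probability at most $e^{-c_1j\cL}$. Fix an integer $j_0\ge4px_0/c_1$. Call an interval $I$ \emph{bad} if $|I|\le j_0T$ and $\log Z^*_{W_+}(I)>x_0\cL$. Set $\hat W_n=\min(W_n,0)$ if $n$ lies in a bad interval, and $\hat W_n=W_n$ otherwise. The first claim follows from Lemma \ref{lem:tail}, a union bound and H\"older's inequality.

If $|I|\le j_0T$, then $\log Z^*_{\hat W_+}(I)\le x_0\cL$. Indeed, either $I$ is not bad, or $\hat W_+=0$ on $I$. For a string $S$ of $j$ cells, \eqref{sub} now gives
\[
\log Z^*_{\hat W_+}(S)\le G_S:=\min\big\{\log Z^*_{W_+}(S),\ \lceil j/j_0\rceil x_0\cL\big\}.
\]
The variables $e^{pG_S}\ind_{\{S\text{ active}\}}$ are independent for non-adjacent strings. If $j>j_0$, the expectation of such a variable is at most $e^{-c_1j\cL/2}$. If $j\le j_0$, Lemma \ref{lem:tail} bounds it by $e^{(s+o(1))\cL}$, where
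\[
s=\max_{0\le x\le x_0}\big\{px-\max(c_1,\bar\kappa t^{-2}x^a)\big\}<0 .\qedhere
\]
\end{proof}

\subsection{Upper bound in Theorem \ref{thm:rep}}
Let $h<0$, $\gep>0$ and $p\in(\frac1{1+\ga},1)$. Take $t=1$ and $\eta=|h|/\sigma$, so that $W\le0$ on inactive cells. Let $x_0<(\bar\kappa/p)^{1/(1-a)}$. We bound $\tf(\gb,h-3\gep|h|)$.

The long scales of $\gb\go$ have total variance at most $CR^{-a}\sigma^2/\cL$. By \eqref{lip}, replacing them by the constant $\gep|h|$ costs at most $C\sigma\exp(-c\gep^2R^a\cL)$. This is negligible for $R$ large. Averaging over the short scales with Jensen's inequality increases the potential by at most $\gb^2\sum_{|n|\le\delta L}\rho_n\le C\delta^{1-a}\sigma$. This is less than $\gep|h|$ for $\delta$ small. By Lemma \ref{lem:cap},
\begin{equation}\label{uprep}
\tf(\gb,h-3\gep|h|)\le\tf(U)+\exp\big(-(\bar\kappa x_0^a-o(1))\cL\big),\qquad U:=\hat W-\gep|h| .
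\end{equation}

We claim that $\tf(U)=0$. Group the active cells visited by the polymer into maximal strings. Between two of these strings the polymer visits only inactive cells, where $U\le-\gep|h|$. Looking at the largest of $k$ jumps shows that $K^{*k}(n)\le Ck^{2+\ga}n^{-1-\ga}$. Hence the total weight of a passage over a distance $n$ is at most $\sum_kK^{*k}(n)e^{-(k-1)\gep|h|}\le Cn^{-1-\ga}$. With $d_i\ge1$ the number of cells between $S_i$ and $S_{i+1}$, we get
\[
Z_U^*([1,NT])\le CNT+\sum_{r\ge1}\ \sum_{S_1<\dots<S_r}C^r\prod_{i\le r}Z^*_{\hat W_+}(S_i)\ind_{\{S_i\text{ active}\}}\prod_{i<r}d_i^{-1-\ga}.
\]
Now use $(\sum z_i)^p\le\sum z_i^p$, the bound \eqref{strings} and $(1+\ga)p>1$. For $\cL$ large they give $\bbE Z^*_U([1,NT])^p\le CNT$ for all $N$, which proves the claim.

In \eqref{uprep}, let $x_0\uparrow(\bar\kappa/p)^{1/(1-a)}$, then $p\downarrow\frac1{1+\ga}$, and then $\gep\downarrow0$ using Proposition \ref{prop:kappa}. This completes the proof of Theorem \ref{thm:rep}.\qed

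\section{On the critical region: renormalization}\label{sec:rg}

From now on $\ga<a/2$, and we fix $\ga<\gamma<\gamma'<a/2$. This section has three parameters. The first is an exponent $p>1/(1-\ga)$, and we write $\bar p=\min(p,2)$. The second is $c_0\in(0,1/20]$. The third is $\gl>0$, so small that
\begin{equation}\label{lambda}
\sum_{n\le\ell}K(n)(e^{\gl n/\ell}-1)\le\bar K(\ell)/10\qquad\text{for all }\ell\ge1.
\end{equation}
We also fix $\zeta$ with $0<\zeta<\min(\gamma-\ga,\,1-\ga-1/\bar p)$. We write $\|\cdot\|_p$ for the norm of $L^p(\bbP)$.

\subsection{The renormalization scheme}
Let $\ell\ge2$ be a power of $2$ and $b=\ell/2$. Let $B_x=(xb,(x+1)b]$. A stationary potential $V$ is \emph{$\ell$-local} if $(V_n)_{n\le0}$ is independent of $(V_n)_{n>b}$. A \emph{cluster} is a finite set of contacts whose gaps are all at most $\ell$. Let $Y(m,n)$ be the part of $Z_{V+h}(m,n)$ that comes from clusters. Write $\bar Y(m,n)=\bar Y(n-m)$ for its mean, and $X=Y-\bar Y$. Define
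\begin{gather*}
\Sigma(h)=\sum_{n\ge0}\bar Y(n),\qquad v(h)=\bar K(\ell)-\frac1{\Sigma(h)},\qquad\Gamma(h)=\bar K(\ell)\sum_{n\ge0}e^{\gl n/\ell}\bar Y(n),\\
\delta_d=\frac{\bar K(\ell)}{\ell}\sup_{|f|\le1}\Big\|\sum_{m\in B_0,\,n\in B_d}f(m,n)X(m,n)\Big\|_p,\qquad
\Delta(h)=\sum_{d\ge0}e^{\gl d/2}\delta_d ,
\end{gather*}
where the supremum is over deterministic $f$. The quantity $v$ is a renormalized pinning parameter, and $\Delta$ is the effective strength of the disorder.

We say that $(V,\ell)$ is \emph{$(\Delta,\iota)$-good with center $h_0$} if $V$ is $\ell$-local, $v(h_0)=0$, $|h_0|\le\iota$, and
\begin{equation}\label{good}
\Gamma(h)\le2,\qquad\Delta(h)\le\Delta,\qquad|h+\log\partial_hv(h)|\le\iota
\end{equation}
throughout the \emph{window} $|h-h_0|\le c_0\bar K(\ell)$. We always have $\iota\le1/10$, so $1/2\le\partial_hv\le2$ in the window. For $V=0$ one finds $v(h)=1-e^{-h}$, and \eqref{lambda} shows that $(0,\ell)$ is $(0,0)$-good.

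\begin{proposition}\label{prop:rg}
Let $M$ be a large enough power of $2$, let $C_0>0$, and let $\ell_j=M^j\ell_0$. Suppose that $V_j=V_0+U_1+\dots+U_j$ is $\ell_j$-local and that $|U_j|\le C_0\sqrt\gb\,\ell_j^{-\gamma}$. Suppose also that $(V_0,\ell_0)$ is $(C_0\sqrt\gb\,\ell_0^{-\zeta},C_0\sqrt\gb)$-good. If $\gb$ is small enough, then every $(V_j,\ell_j)$ is $(C\sqrt\gb\,\ell_j^{-\zeta},C\sqrt\gb)$-good, with centers satisfying $|h_j-h_{j-1}|\le C_0\sqrt\gb\,\ell_j^{-\gamma}$. The constants do not depend on $\ell_0$.
\end{proposition}

\begin{proof}
Let $(V,\ell)$ be $(\Delta,\iota)$-good with $\Delta\le1/M$. Let $\ell'=M\ell$ and $\vartheta=\bar K(\ell')/\bar K(\ell)$, which is of order $M^{-\ga}$. Primes refer to the cutoff $\ell'$. In Steps 1 and 2 the constants do not depend on $M$, and $h$ lies in the \emph{doubled window} $|h-h_0|\le2c_0\bar K(\ell')$. This is contained in the old window.

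\smallskip\noindent{\bf STEP 1: Changing the cutoff, first moments.}
Let $J(m,n)=K(n-m)\ind_{\{\ell<n-m\le\ell'\}}$. As matrices, $Y'=\sum_{i\ge0}Y(JY)^i$. Successive clusters are independent, so $\bar Y'=\sum_{i\ge0}\bar Y(J\bar Y)^i$.

Let $S=\sum_ne^{\gl n/\ell'}\bar Y(n)$. By convexity, $S\le\Sigma+2/(M\bar K(\ell))$. Since $|v|\le4c_0\bar K(\ell')$, it follows that $1/S\ge\bar K(\ell)-4c_0\bar K(\ell')-3\bar K(\ell)/M$. By \eqref{lambda},
\[
\frac1S-\sum_ne^{\gl n/\ell'}J(0,n)\ge\bar K(\ell')\Big(1-4c_0-\frac1{10}-\frac3{M\vartheta}\Big)\ge\frac{\bar K(\ell')}2
\]
for $M$ large. Summing the geometric series gives $\Gamma'\le2$. It also gives $1/\Sigma'=1/\Sigma-\bar K(\ell)+\bar K(\ell')$, that is, $v'=v$.

\smallskip\noindent{\bf STEP 2: Changing the cutoff, fluctuations.}
Telescoping the products gives
\begin{equation}\label{res}
X'=(\Id+Y'J)\,X\,(\Id+J\bar Y').
\end{equation}
Fix $j$ and a test function $|f|\le1$ on $B_0'\times B_j'$. By \eqref{res}, $\sum fX'=\sum_{x,d\ge0}D_{x,d}$, where
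\[
D_{x,d}=\sum_{s\in B_x,\,t\in B_{x+d}}\phi(s,t)X(s,t),\qquad
\phi(s,t)=\sum_{m\in B_0',\,n\in B'_j}(\Id+Y'J)(m,s)\,f(m,n)\,(\Id+J\bar Y')(t,n).
\]
For $s\in B_x$, the function $\phi$ depends only on the potential at sites up to $(x-1)b$. Hence it is independent of the variables $X(s,t)$. Moreover $|\phi|\le P_xQ_{x+d,j}$, where
\[
P_x=\max_{s\in B_x}\sum_{m\in B_0'}(\Id+Y'J)(m,s),\qquad Q_{y,j}=\max_{t\in B_y}\sum_{n\in B_j'}(\Id+J\bar Y')(t,n).
\]
Conditioning on these sites, we get
\begin{equation}\label{onecl}
\|D_{x,d}\|_p\le\frac\ell{\bar K(\ell)}\,\delta_d\,\|P_x\|_p\,Q_{x+d,j}.
\end{equation}

Put $\mathsf P_i=\max_{B_x\subset B_i'}\|P_x\|_p$ and $\mathsf Q_i=\max_{B_y\subset B_0'}Q_{y,i}$. Let $\Delta'_n=\sum_{i\le n}e^{\gl i/2}\delta_i'$. This is finite, because each $Y'(m,m')$ is a finite sum of products of independent variables in $L^p$. We claim that
\begin{equation}\label{PQ}
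\sum_{i\ge0}e^{\gl i/2}\mathsf Q_i\le\frac C\vartheta,\qquad\sum_{i\le n}e^{\gl i/2}\mathsf P_i\le\frac C\vartheta\,(1+M\Delta_n').
\end{equation}
The first bound follows from $\Gamma'\le2$, since $J$ has mass at most $\bar K(\ell)$. For the second, let $\bar J(t)=\max_{s\in B_x}J(t,s)$ with $B_x\subset B_i'$. This function is supported in $B'_{i-2}\cup B'_{i-1}\cup B'_i$. It is at most $C\bar K(\ell)/\ell$, and its sum is at most $C\bar K(\ell)$. We have $P_x\le\ind_{\{i=0\}}+\sum_{m\in B_0'}\sum_tY'(m,t)\bar J(t)$. Split $Y'=\bar Y'+X'$. The mean is controlled by $\Gamma'\le2$ as before. The fluctuation has norm at most $CM\vartheta^{-1}(\delta'_{i-2}+\delta'_{i-1}+\delta_i')$. This proves \eqref{PQ}.

Now fix $d$ and $i$, and consider the $M$ indices $x$ with $B_x\subset B_i'$. Along each residue class modulo $d+2$, the $D_{x,d}$ are martingale differences. Burkholder's inequality gives $\|\sum\xi_k\|_p\le C(\sum\|\xi_k\|_p^{\bar p})^{1/\bar p}$ for any martingale differences $\xi_k$. Thus
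\[
\Big\|\sum_{x:\,B_x\subset B_i'}D_{x,d}\Big\|_p\le C(d+2)M^{1/\bar p}\max_x\|D_{x,d}\|_p .
\]
The block $B_{x+d}$ lies in $B'_{i+i'}$ with $i'\in\{\lfloor d/M\rfloor,\lfloor d/M\rfloor+1\}$, and then $Q_{x+d,j}\le\mathsf Q_{j-i-i'}$. Sum over $i$, $d$ and $j\le n$, using \eqref{onecl} and \eqref{PQ}:
\[
\Delta_n'\le C\,\frac\vartheta M\,M^{1/\bar p}\,\frac{1+M\Delta_n'}{\vartheta^2}\sum_d(d+2)e^{\gl d/(2M)}\delta_d
\le CM^{1/\bar p-1+\ga}\,\Delta\,(1+M\Delta_n').
\]
Fix $M$ so large that $CM^{1/\bar p-1+\ga}\le M^{-\zeta}/12$. Since $M\Delta\le1$, we conclude that $\Delta'(h)\le M^{-\zeta}\Delta/6$.

\smallskip\noindent{\bf STEP 3: Adding one scale.}
We now keep the cutoff $\ell'$ and drop the primes on $Y,\Sigma,v,\Gamma$. Let $V+U$ be $\ell'$-local with $|U|\le z$, and suppose that $\eta:=z/\bar K(\ell')$ is small. Let $Y^\pm$ be the kernels of $V$ at $h\pm z$. The kernel of $V+U$ at $h$ lies between $Y^-$ and $Y^+$. The same holds for the derivatives in $h$, which weight each cluster by its cardinality.

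Hence the new function $v$ vanishes at a point within distance $z$ of $h_0$. If $h$ is in the new window, then $h\pm z$ is well inside the doubled window, so the new $\Gamma$ is at most $2$. We have $\partial_hv=\partial_h\Sigma/\Sigma^2$ and $\Sigma(h+z)/\Sigma(h-z)\le1+C\eta$. Therefore $\iota$ increases by at most $C\eta$.

For the fluctuations, write the new kernel as $Y^-$ plus a term lying between $0$ and $Y^+-Y^-$. This bounds the new $\Delta(h)$ by
\[
2\Delta'(h-z)+\Delta'(h+z)+C\big(\Gamma(h+z)-\Gamma(h-z)\big)\le\tfrac12M^{-\zeta}\Delta+C\eta .
\]
Here we used that $\Gamma$ is convex in $h$ and lies in $[0,2]$ on the doubled window.

\smallskip\noindent{\bf STEP 4: Iteration.}
At stage $j$ we have $\eta\le C\sqrt\gb\,\ell_j^{\ga-\gamma}\le C\sqrt\gb\,\ell_j^{-\zeta}$. The successive parameters therefore satisfy $\ell_j^\zeta\Delta_j\le\frac12\ell_{j-1}^\zeta\Delta_{j-1}+C\sqrt\gb$ and $\iota_j\le\iota_{j-1}+C\sqrt\gb\,\ell_j^{-\zeta}$. For small $\gb$ the induction closes.
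\end{proof}

\begin{lemma}\label{lem:fin}
Let $(V,\ell)$ be $(\Delta,\iota)$-good with $\Delta\le1$, let $h$ be in the window, and let $|I|\le\Lambda\ell$. Then $Z=Z_{V+h}$ satisfies
\[
\bbE Z(I)\le C_\Lambda\ell^{1+\ga},\qquad\|Z(I)-\bbE Z(I)\|_p\le C_\Lambda\Delta\,\ell^{1+\ga}.
\]
\end{lemma}

\begin{proof}
A configuration in $I$ has at most $\Lambda+1$ clusters, and $\Sigma\bar K(\ell)\le2$. This gives the first bound. Identity \eqref{res} holds with $Z$ in place of $Y'$ and with $J(m,n)=K(n-m)\ind_{\{n-m>\ell\}}$. It expresses $Z(I)-\bbE Z(I)$ as a sum of $O(\Lambda^2)$ terms $D_{x,d}$. In each of them $|\phi|\le C_\Lambda(1+\ell^{-1-\ga}Z(I'))$, where $I'=I\cap(-\infty,(x-1)b]$ is empty or shorter than $I$ by at least $b$. Argue as in \eqref{onecl} and use induction on $\lceil2\Lambda\rceil$.
\end{proof}

\subsection{Consequences of the scheme}

\begin{proposition}\label{prop:cons}
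In the setting of Proposition \ref{prop:rg}, let $V_\infty=\lim V_j$ and $h_\infty=\lim h_j$.
\begin{itemize}
\item[(i)] For every $\gep>0$ there is $u_0>0$ such that, for $\gb$ small and $0\le u\le u_0\ell_0^{-\ga}$,
\[
|\tf(V_\infty+h_\infty+u)-\tf_0(u)|\le\gep\,\tf_0(u).
\]
\item[(ii)] For $\gb$ small and $N\ge C\ell_0$, with probability at least $3/4$,
\[
\sum_{1\le m\le n\le N}K(m)\,Z_{V_\infty+h_\infty}(m,n)\ge(N/\ell_0)^\ga(\log N)^{-C}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We use throughout that $|V_\infty+h_\infty-V_j-h_j|\le C\sqrt\gb\,\ell_j^{-\gamma}$.

(i) By monotonicity we may assume $u>0$. Take $\eta$ small, and choose $\ell=\ell_j$ with $\eta/M<\ell\,\tf_0(u)\le\eta$. This is possible if $u_0$ is small. It suffices to treat $V_j+h_j+u'$ with $u'=(1+O(\sqrt\gb))u$. This parameter is in the window, and $v=(1+O(u+\sqrt\gb))u$.

For $s=(1\pm\gep)\tf_0(u)$, let $S=\sum_ne^{-sn}\bar Y(n)$. Since $\Gamma\le2$,
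\[
\frac1S-\sum_{n>\ell}K(n)e^{-sn}=\sum_{n\ge1}K(n)(1-e^{-sn})-v+O\big(s\ell\bar K(\ell)\big).
\]
The sum on the right is $((1\pm\gep)^\ga+o(1))u$ as $u\to0$, and the last term is $O(\eta^{1-\ga}u)$. So for $\eta$, $u_0$ and $\gb$ small, the left-hand side has the sign $\pm$.

With the sign $+$, we get $\sum_ne^{-sn}\bbE Z(0,n)<\infty$, so the free energy is at most $s$.

With the sign $-$, the measure $n\mapsto e^{-sn}\sum_{i<n-\ell}\bar Y(i)K(n-i)$ has mass at least $1$. It describes one cluster followed by one long gap. Once normalized, it has mean $\bar n\in[\ell,C\ell]$ and variance at most $C\ell^2$, because $s\ell\ge\eta/(2M)$. By Chebyshev's inequality, for a large constant $k$, the sum of $k$ independent copies lies within $(1\pm\gep)k\bar n$ with probability at least $1/2$. Append a last cluster of length at most $C\ell$; these have total mean weight at least $c\ell^\ga$. Sum over $\ell$ starting points. For $N=\lceil(1+2\gep)k\bar n\rceil$ we obtain
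\[
\bbE Z([1,N])\ge c\,\ell^{1+\ga}e^{(1-\gep)sk\bar n}.
\]
By Lemma \ref{lem:fin}, $Z([1,N])$ exceeds half of this bound with probability $1-O(\sqrt\gb)$. Lemma \ref{lem:rare} bounds the free energy below by $(1-O(\sqrt\gb))\big((1-\gep)sk\bar n-C\log k\big)/N$. This is at least $(1-4\gep)s$ for $k$ large and $\gb$ small.

(ii) Let $N_0=N_1=\ell_0$, and let $N_{i+1}$ be the smallest $\ell_j$ with $\ell_j\ge N_i^{1+\zeta/2}$. Stop at the largest $\ell_j\le N/C$, decreasing the last term if needed. Call that term $N_r$; then $r\le C\log\log N$.

We let the polymer run through $r$ successive clusters. The $i$-th has cutoff $N_i$ and length at most $CN_i$. It starts in an interval of length $N_{i-1}/2$, placed just after the region allotted to the previous clusters. The jump into this interval has weight at least $cN_{i-1}^{-1-\ga}$.

Bound the potential from below on the $i$-th region by $V_j+h_j-C\sqrt\gb\,\ell_j^{-\gamma}$, where $\ell_j=N_i$. This parameter is in the window. The total weight of the choices for the $i$-th cluster then has mean at least $cN_{i-1}N_i^\ga$. Its fluctuation has $L^p$ norm at most $C\sqrt\gb\,N_i^{1+\ga-\zeta}$. So it is below half its mean with probability at most $C\sqrt\gb\,N_i^{-\zeta/2}$. These probabilities sum to $O(\sqrt\gb)$. Outside these events, the total weight is at least $\prod_ic(N_i/N_{i-1})^\ga=c^r(N_r/\ell_0)^\ga$.
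\end{proof}

\section{On the critical region: large fields}\label{sec:crit}

We now prove Theorem \ref{thm:irr}. We work in regime (A) with $h=0$, so $\cL=L=\gb^{-2/(1-a)}$ and $\bar\kappa=\kappa:=\kappa(0)>0$. Let $x_*=((1-\ga)\kappa)^{1/(1-a)}$, and note that $\kappa x_*^a=\cR$. It is enough to find, for each fixed $\gep$, some $h_*(\gb)\to0$ satisfying \eqref{main} for small $\gb$. A diagonal argument then removes the dependence on $\gep$.

\subsection{Construction of the pseudo-critical point}
\ \par
\smallskip\noindent{\bf STEP 0: Parameters.}
Fix $x_0<x_*$ close to $x_*$. Then $\kappa x_0^{a-1}>1/(1-\ga)$. So we can choose a small $\gep_0>0$ and exponents such that
\[
\frac1{1-\ga}<p<p_1<p_2<(1-\gep_0)^2\kappa x_0^{a-1},\qquad(1-\gep_0)^2\kappa x_0^a>\cR-\gep .
\]
Take $q\ge2p_1$ with $1/q\le1/p_1-1/p_2$. We use Section \ref{sec:rg} first with parameters $(2q,c_0,\gl)$, and then with $(p,c_0/2,\gl/4)$. We fix $\zeta$ and $M$ suitable for both.

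\smallskip\noindent{\bf STEP 1: The bounded background.}
Let $[x]_\theta$ be the truncation of $x$ to $[-\theta,\theta]$. Set
\[
\theta_k=\sqrt\gb\,2^{-\gamma k},\qquad\tilde V^k=[\gb\go^k]_{\theta_k},\qquad\tilde V=\sum_k\tilde V^k .
\]
By \eqref{var}, and because $2\gamma<a$, we have for all $s\ge\theta_k$
\begin{equation}\label{large}
\bbP\Big(\max_{1\le n\le2^k}|\gb\go_n^k|\ge s/2\Big)\le\exp\big(-c\,2^{ak}s^2/\gb^2\big),\qquad 2^{ak}s^2/\gb^2\ge2^{(a-2\gamma)k}/\gb .
\end{equation}
Let $\ell_j=2M^j$, $\tilde V_0=0$ and $\tilde V_j=\sum_{2^k\le\ell_j/2}\tilde V^k$ for $j\ge1$. Proposition \ref{prop:rg} applies with the first set of parameters. We call the centers $\tilde h_j$.

Let $C_1$ be a large constant, and for long scales put $\Theta_k=C_1(L/2^k)^{a/2}$. Let $\ell=\ell_{j_*}$ be the first $\ell_j\ge L^2$ such that $C_1(L/2^k)^{a/2}\le\theta_k$ whenever $2^k>\ell_j/2$. Then $\ell\le L^C$, so $e^{-c/\gb}$ is smaller than any power of $1/\ell$. Write $\tilde V_*=\tilde V_{j_*}$. Until Step 4, $h$ is any point of the window of $(\tilde V_*,\ell)$.

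Let $\cZ_U(I)$ be defined as $Z^*_{\tilde V_*+h+U}(I)$, but with the kernel $K(n)e^{\gl n/\ell}\ind_{\{n\le\ell\}}$. This kernel is at most $1$ for small $\gb$, so \eqref{sub} holds for $\cZ$. The next lemma says that cutting the system has only a polynomial cost.

\begin{lemma}\label{lem:cut}
Consider finitely many disjoint intervals $I$, with constants $s_I$ such that $0\le s_I\le|I|^{-\gamma}$ if $|I|<\ell$, and $s_I=0$ otherwise. Then
\[
\Big\|\prod_I\cZ_{s_I}(I)\Big\|_q\le\prod_I(2|I|)^C .
\]
\end{lemma}

\begin{proof}
We bound each $\cZ_{s_I}(I)$ by a variable $\Xi_I$ with $\|\Xi_I\|_{2q}\le(2|I|)^C$. This variable will depend only on those $g_{r,x}$ that have $r\le|I|$ and affect a site of $I$.

If $|I|\ge\ell$, take $\Xi_I=\cZ_0(I)$ and use \eqref{good}. If $|I|$ is less than a large constant, take $\Xi_I$ deterministic. Otherwise $\ell_j\le|I|<\ell_{j+1}$ for some large $j<j_*$. Since $\gamma>\ga$ and $\bar K(\ell)\le\bar K(\ell_j)/2$, we then have
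\[
\tilde V_*+h+s_I\le V':=\tilde V_j+\tilde h_j+c_0\bar K(\ell_j).
\]
Take $\Xi_I=e^\gl Z^*_{V'}(I)$ and use Lemma \ref{lem:fin}.

Each $g_{r,x}$ affects $r$ consecutive sites, and these meet at most two disjoint intervals of length at least $r$. Finner's inequality \cite{F} states that $\bbE\prod f_i\le\prod\|f_i\|_2$ for non-negative functions of independent variables, provided that each variable enters at most two of the $f_i$. Apply it to $f_I=\Xi_I^q$.
\end{proof}

\noindent{\bf STEP 2: Putting the large fields back.}
The constants $\delta,R,\eta$ are chosen in Step 3. The constant in Lemma \ref{lem:cut} does not depend on them. Let $\hat W$ be given by Lemma \ref{lem:cap}, with $t=1/(1-\gep_0)$, exponent $p_2$ and the present $x_0$. Define
\[
\hat V=\sum_{k\text{ short}}\gb\go^k+(1-\gep_0)\hat W+\sum_{k\text{ long}}[\gb\go^k]_{\max(\theta_k,\Theta_k)} .
\]
Let $\hat V_*$ be the same sum without the scales $2^k>\ell/2$. It is $\ell$-local, and $\hat V-\hat V_*=\tilde V-\tilde V_*$.

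For a long scale, $2^{ak}\Theta_k^2/\gb^2=C_1^2L$. So for $C_1$ large, \eqref{var}, \eqref{large} and Lemma \ref{lem:cap} give, at any site $n$,
\begin{equation}\label{close}
\bbE(\gb\go_n-\hat V_n)_+\le e^{-(\cR-\gep)L},\qquad
\bbP(\hat V_n>\gb\go_n)+\bbE(\hat V_n-\gb\go_n)_+\le e^{-2\cR L}.
\end{equation}
They also give
\begin{equation}\label{close2}
\bbP(\hat V_n\ne\tilde V_n)+\bbE|\gb\go_n-\tilde V_n|\le e^{-c/\gb}.
\end{equation}

Put $\Theta_k=\infty$ for short scales and $\Theta_k=2\eta$ for intermediate scales. For those $k$ with $\Theta_k>\theta_k$, all of which satisfy $2^k\le\ell/2$, let
\[
U^k=\min(|\gb\go^k|,\Theta_k)\,\ind_{\{|\gb\go^k|>\theta_k\}}.
\]
Let $U^{\rm dr}$ equal $\hat W_++C\sqrt\gb$ on active cells and $0$ elsewhere. We have $\sum_k|\tilde V^k|\le C\sqrt\gb$, and $(1-\gep_0)\hat W\le\gb\go^\md\le\eta$ on inactive cells. Hence
\[
\hat V_*\le\tilde V_*+\sum_kU^k+(1-\gep_0)U^{\rm dr}.
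\]
Let $\hat Y$ and $\tilde Y$ be the cluster kernels of $\hat V_*+h$ and $\tilde V_*+h$, with cutoff $\ell$. For any weights $w_k>0$ with $\sum_kw_k\le\gep_0$, convexity gives
\begin{equation}\label{convex}
e^{\gl n/\ell}\hat Y(0,n)\le\sum_kw_k\,\cZ_{U^k/w_k}([0,n])+\cZ_{U^{\rm dr}}([0,n]).
\end{equation}

\smallskip\noindent{\bf STEP 3: A moment bound.}
We show that $\delta,R,\eta$ and the $w_k$ can be chosen so that every $\cZ$ in \eqref{convex} has $L^{p_1}$ norm at most $\ell^{C(1+n/\ell^2)}$. In each case we cut $[0,n]$ at the multiples of $\ell^2$, among other points. Each uncharged interval then costs $\ell^C$ in Lemma \ref{lem:cut}.

\smallskip{\bf (a)} \emph{One scale.} Cut $\mathbb Z$ into blocks $B$ of length $2^k$. Let $s_B=0$ if $U^k$ vanishes on $B$. Otherwise let $s_B$ be the smallest number $2^i\theta_k$, $i\ge0$, that bounds $U^k$ on $B$. Then $s_B\le2\Theta_k$. Non-adjacent blocks are independent. So by \eqref{large}, a given configuration $\mathbf s=(s_B)$ has probability at most $\prod_B\exp(-c2^{ak}s_B^2/\gb^2)$.

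Fix $\mathbf s$ and cut at the ends of the blocks with $s_B>0$. On such a block, $U^k/w_k\le z:=s_B/w_k$. If $z>1$, we bound the partition function of the block by $e^{C2^kz}$. If $z\le1$, we cut the block into intervals of length $\lfloor z^{-1/\gamma}\rfloor$ and one remainder. In Lemma \ref{lem:cut}, these contribute at most $C\log\ell+C2^kz^{1/\gamma}\log(2/z)$ to the logarithm. In both cases the contribution of the block is at most
\[
C\log\ell+C2^k\min(z^2,z^{1/\gamma'}).
\]
We separate the event $\{\mathbf s\}$ from the background by the Cauchy--Schwarz inequality, using $q\ge2p_1$. Summing over $\mathbf s$,
\[
\|\cZ_{U^k/w_k}([0,n])\|_{p_1}\le\ell^{C(1+n/\ell^2)}\prod_B\Big(1+\sum_s\ell^Ce^{C2^k\min\{(s/w_k)^2,(s/w_k)^{1/\gamma'}\}-c2^{ak}s^2/\gb^2}\Big).
\]
Here $s$ ranges over the numbers $2^i\theta_k\le2\Theta_k$. Recall that $\gb^{-2}=L^{1-a}$. The first term in the exponent is at most half of the second if, for a large constant $C_2$,
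\[
w_k=\begin{cases}C_2(2^k/L)^{(1-a)/2}&\text{for short }k,\\
C_2\big((2^k/L)^{1-a}\,\Theta_k^{1/\gamma'-2}\big)^{\gamma'}&\text{otherwise.}\end{cases}
\]
With this choice, the second part of \eqref{large} shows that each factor of the product is at most $1+e^{-c/\gb}$. This gives the required bound.

It remains to check that $\sum_kw_k\le\gep_0$. The short scales contribute $O(\delta^{(1-a)/2})$. For long scales $w_k=C(2^k/L)^{\gamma'-a/2}$, so they contribute $O(R^{\gamma'-a/2})$; this uses $\gamma'<a/2$. We fix $\delta$ small and $R$ large. There are then boundedly many intermediate scales, each with $w_k\le C\eta^{1-2\gamma'}$. Finally we fix $\eta$ small.

\smallskip{\bf (b)} \emph{Droplets.} Among the cells meeting $[0,n]$, fix the maximal active strings $S_i$, with $j_i$ cells each, and cut at their ends. On $S_i$ the potential is at most $\hat W_++o(1)$. So $S_i$ contributes at most $e^{o(j_iL)}Z^*_{\hat W_+}(S_i)$.

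Apply H\"older's inequality, with \eqref{strings} in $L^{p_2}$ for the strings and Lemma \ref{lem:cut} in $L^q$ for the other intervals. This configuration contributes at most $\ell^{C(1+n/\ell^2)}\prod_i\ell^Ce^{-cj_iL}$ to the $L^{p_1}$ norm. The sum over configurations is at most $\ell^{C(1+n/\ell^2)}(1+e^{-cL})^{n+1}$, as required.

\smallskip
We have proved that $\|\hat Y(0,n)\|_{p_1}\le\ell^Ce^{-\gl n/(2\ell)}$ for all $n$. By Lemma \ref{lem:cut}, the same bound holds for $\tilde Y$. The two kernels agree unless $\hat V\ne\tilde V$ somewhere in $[0,n]$. Since $p<p_1$, H\"older's inequality and \eqref{close2} give
\begin{equation}\label{diff}
\|\hat Y(0,n)-\tilde Y(0,n)\|_p\le e^{-c/\gb}e^{-\gl n/(3\ell)}\qquad\text{for all }n\ge0 .
\end{equation}
A cluster in $[0,n]$ has at most $n+1$ points, so \eqref{diff} also holds for the derivatives in $h$.

\smallskip\noindent{\bf STEP 4: The second run of the scheme.}
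We switch to the parameters $(p,c_0/2,\gl/4)$. By \eqref{diff}, the quantities $\Sigma$, $\partial_h\Sigma$, $\Gamma$ and $\Delta$ for $\hat V_*$ differ by at most $e^{-c/\gb}$ from those for $\tilde V_*$, on the whole old window. For $\tilde V_*$, the change of parameters does not increase $\Delta$. By convexity in $\gl$, it brings $\Gamma$ below $3/2$.

Therefore $(\hat V_*,\ell)$ is $(C\sqrt\gb\,\ell^{-\zeta},C\sqrt\gb)$-good, with center within $e^{-c/\gb}$ of $\tilde h_{j_*}$. We apply Proposition \ref{prop:rg}, starting from $(\hat V_*,\ell)$ and adding the remaining scales of $\tilde V$. The limiting potential is $\hat V$. We \emph{define} $h_*$ as the limiting center. Then
\begin{equation}\label{hstar}
|h_*|\le C\sqrt\gb,\qquad|h_*-\tilde h_\infty|\le C\sqrt\gb\,\ell^{-\gamma}.
\end{equation}

\subsection{Comparison with the homogeneous model}
We claim that, for $\gb$ small and all $u\ge0$,
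\begin{equation}\label{compare}
(1-\gep/2)\tf_0(u)-e^{-2\cR L}\le\tf(\gb,h_*+u)\le(1+\gep)\tf_0(u)+e^{-(\cR-\gep)L}.
\end{equation}
Let $u_1$ be a small constant. There are three ranges of $u$.
\begin{itemize}
\item For $u\le\ell^{-\gamma}$, apply Proposition \ref{prop:cons}(i) to the second run, and use \eqref{lip} and \eqref{close}.
\item For $\ell^{-\gamma}\le u\le u_1$, apply it to the first run. By \eqref{hstar}, $h_*-\tilde h_\infty=o(u)$. By \eqref{close2}, replacing $\gb\go$ with $\tilde V$ costs $e^{-c/\gb}=o(\tf_0(u))$.
\item For $u\ge u_1$, use $|\tf(\gb,h_*+u)-\tf_0(u)|\le\gb+|h_*|$.
\end{itemize}
This proves \eqref{compare}, and in particular the upper bound in \eqref{main}.

\subsection{Lower bound at the pseudo-critical point}
It remains to prove that
\begin{equation}\label{floor}
\tf(\gb,h_*)\ge e^{-(\cR+\gep/2)L}.
\end{equation}
Indeed, we may assume $\gep<\cR$. Combining \eqref{floor} and the left inequality in \eqref{compare}, with weights $\gep/2$ and $1-\gep/2$, then gives the lower bound in \eqref{main}.

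Take $x$ slightly larger than $x_*$, so that $\kappa x^a<x/(1-\ga)$. Choose $y$ and $\gep_1\in(0,y)$ with
\[
\kappa x^a<y<\cR+\gep/4,\qquad(1-\ga)y+2\ga\gep_1<x,
\]
and let $N=\lceil e^{(y-\gep_1)L}\rceil$. Let $\cD$ and $n$ be given by Lemma \ref{lem:low} with $h=0$. Write $Z=Z_{h_*+\gb\go}$. Since $h_*\to0$, we have $Z(0,n)\ge e^{(x-o(1))L}$ on $\cD$.

By \eqref{close}, $\gb\go\ge\hat V$ on any given $N$ sites with probability $1-o(1)$. So Proposition \ref{prop:cons}(ii) shows that the event
\[
\mathcal G^+=\Big\{\sum_{1\le m\le m'\le N}K(m)Z(n+m,n+m')\ge(N/\ell)^\ga(\log N)^{-C}\Big\}
\]
has probability at least $1/2$. The law of $\go$ is invariant under reflection, so the same holds for the mirror event $\mathcal G^-$ to the left of $0$. The events $\cD$ and $\mathcal G^\pm$ are increasing in the variables $g_{r,x}$. By the Harris inequality, $\mathcal A=\cD\cap\mathcal G^+\cap\mathcal G^-$ has probability at least $e^{-yL}/4$.

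Consider the translates of $\mathcal A$ by the multiples of $\lceil L^2\rceil$ in $[0,N]$. There are $e^{(y-\gep_1-o(1))L}$ of them. The linear forms defining two different translates of $\cD$ have correlation $O(L^{-a})$. Looking at their sum shows that both events occur with probability at most $e^{-(2y-o(1))L}$. By Bonferroni's inequality, some translate of $\mathcal A$ occurs with probability at least $e^{-(\gep_1+o(1))L}$. In that case
\[
Z([-N,3N])\ge N^{2\ga}e^{(x-o(1))L}.
\]
Lemma \ref{lem:rare} now gives
\[
\tf(\gb,h_*)\ge e^{-(y+o(1))L}\big(x+2\ga(y-\gep_1)-(1+\ga)y-o(1)\big)L .
\]
The bracket has a positive limit by our choice of $\gep_1$. This proves \eqref{floor}, and Theorem \ref{thm:irr}.\qed

\appendix
\section{Proof of Proposition \ref{prop:kappa}}

Optimizing over dilations of the profile gives
\begin{equation}\label{hls}
\kappa(h)=\frac2{a^a(2-a)^{2-a}}\ \inf_\mu\frac{\cE_h(\mu)^{2-a}}{D(\mu)} .
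\end{equation}
The Riesz rearrangement inequality and the bathtub principle \cite[Theorems 3.7 and 1.14]{LL} show that, for $0\le\mu\le1$,
\[
D(\mu)\le\frac{2c_\rho}{(1-a)(2-a)}\Big(\int\mu\Big)^{2-a},
\]
with equality for indicators of intervals. Also $|h|\int\mu\le\cE_h(\mu)\le(|h|+\psi(1))\int\mu$. This gives positivity for $h<0$ and the asymptotics as $h\to-\infty$. It also shows that $\inf_\mu(x+\int\mu)^2/(2D(\mu))=\bar\kappa x^a$ in regime (B), as used in Lemma \ref{lem:low}.

For $t\in(0,1)$ we have $t\cE_h\le\cE_{th}\le\cE_h$. So $t^{2-a}\kappa(h)\le\kappa(th)\le\kappa(h)$, and $\kappa$ is continuous on $(-\infty,0)$. Continuity at $0$ follows by exchanging the infima over $h$ and over $\mu$.

Suppose that $\ga\le a/2$. Then $\tf_0(u)\le Cu^{1/\ga}$ for $u\ge0$, so $\psi(m)\ge cm^{1/(1-\ga)}\ge cm^{2/(2-a)}$. The Hardy--Littlewood--Sobolev inequality \cite[Theorem 4.3]{LL} states that $D(\mu)\le C(\int\mu^{2/(2-a)})^{2-a}$. Hence $\kappa(0)>0$ by \eqref{hls}.

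Suppose that $\ga>a/2$. Then $\tf_0(u)\ge cu^\nu$ on $[0,1]$ for some $\nu\in(1,2/a)$, so $\psi(m)\le Cm^{\nu/(\nu-1)}$ for small $m$. For $\mu=m\ind_{[0,1]}$, the ratio in \eqref{hls} is at most $Cm^{(2-a\nu)/(\nu-1)}$. This tends to $0$ with $m$, so $\kappa(0)=0$.\qed

\end{document}
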